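\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\RE}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{An Upper Bound Theorem for Coverings in Hilbert Geometry,\\
and Nearest Neighbor Searching Below the Exponent $d/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an upper bound theorem for coverings in Hilbert geometry. Fix the dimension $d$, and let $K \subset \RE^d$ be a fat convex body that is $\eps$-approximated by a polytope with $m$ vertices, or by one with $m$ facets. For every integer $0 \le k \le (d-1)/2$, the number of unit Hilbert balls needed to cover $(1-\eps)K$ is, up to logarithmic factors, at most
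\[
    \frac{m^{\gamma}}{\eps^{(d-1-k)/2}}, \qquad\text{where } \gamma \le \frac{k(k+1)}{2(d-k)}.
\]
The same quantity bounds the cost of converting between approximation by vertices and approximation by facets. The exponent $\gamma$ is optimal to within a factor of $2d/(d-k)$.

As a consequence, Euclidean $(1+\eps)$-approximate nearest neighbor queries on $n$ points can be answered in $O(\log(n/\eps))$ time with space $O\bigl(n/\eps^{d/2-\sqrt{d/2}+5/4}\bigr)$, compared with the previous $O(n/\eps^{d/2})$. We also show that in the model of polyhedral covers, polylogarithmic query time forces the exponent to be at least $d/2-2\sqrt d$.
\end{abstract}

\section{Introduction}

Two classical theorems limit the number of facets needed to describe a convex body in $\RE^d$. McMullen's upper bound theorem~\cite{McM70} states that a polytope with $m$ vertices has $O(m^{\lfloor d/2\rfloor})$ facets. The theorems of Dudley~\cite{Dud74} and of Bronshteyn and Ivanov~\cite{BrI76} state that every body of unit diameter can be approximated within $\eps$ using $O(1/\eps^{(d-1)/2})$ facets, or that many vertices. Once $m \ge 1/\eps$, the first bound adds nothing to the second. Yet $1/\eps$ vertices are far fewer than the $1/\eps^{(d-1)/2}$ that a ball requires, and one may ask whether a polytope with so few vertices can be as hard to approximate as a ball.

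This question governs the cost of approximate nearest neighbor searching in fixed dimension. For logarithmic query time, approximate Voronoi diagrams use space roughly $n/\eps^d$~\cite{Har01,AMM09}. Arya, da Fonseca, and Mount~\cite{AFM17} lowered this to $O(n/\eps^{d/2})$, which to our knowledge is the best bound available. Their method reduces the problem to about $n$ polytopes in $\RE^{d+1}$ and covers each with Macbeath regions, which are essentially balls in its Hilbert geometry~\cite{AbM18,AbM24}. Each polytope is charged Dudley's bound in full, although an average one has very few facets.

Arya and Mount~\cite{ArM26} recently showed that Hilbert covering numbers are invariant under polarity, up to a factor $c^d$. In this paper, we bound these covering numbers in terms of the number of vertices, and their duality carries the bound over to facets.

Let $B$ be the Euclidean unit ball. We call $K$ \emph{$\kappa$-fat} if $B \subseteq K \subseteq \kappa B$. By John's theorem, every convex body has a $d$-fat affine image. A polytope $P$ \emph{$\eps$-approximates} $K$ if $(1-\eps)K \subseteq P \subseteq K$. Let $N^H_K(G)$ be the least number of unit balls of the Hilbert geometry of $K$ that cover $G$. Throughout, $d \ge 2$ and $0<\eps\le 1/4$, and the constants in $\lesssim$, $\asymp$, and $O(\cdot)$ depend only on $d$ and $\kappa$ unless stated otherwise. Define
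\[
    \gamma_{d,k} ~:=~ \sum_{j=1}^{k} \frac{k+1-j}{d-j} ~\le~ \frac{k(k+1)}{2(d-k)}.
\]

\begin{theorem}[Upper bound theorem for Hilbert coverings] \label{thm:cover}
Let $K \subset \RE^d$ be a $\kappa$-fat convex body that is $\eps$-approximated by a polytope with at most $m$ vertices, or by one with at most $m$ facets. For every integer $0 \le k \le (d-1)/2$,
\[
    N^H_K\bigl((1-\eps)K\bigr) ~\lesssim~ \frac{m^{\gamma_{d,k}}}{\eps^{(d-1-k)/2}}\,\log^{2d}\frac1\eps .
\]
\end{theorem}

The case $k=0$ has Dudley's exponent. If $m=\eps^{-a/2}$ with $1 \ll a \ll d$, then the choice $k \approx d/a$ lowers the exponent of $1/\sqrt{\eps}$ by about $d/(2a)$. Let $v_K(\eps)$ and $f_K(\eps)$ be the least numbers of vertices and of facets, respectively, of an $\eps$-approximating polytope.

\begin{theorem}[Vertices versus facets] \label{thm:approx}
Let $0 \le k \le (d-1)/2$ be an integer.
\begin{enumerate}
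\item[$(i)$] Every $\kappa$-fat convex body $K \subset \RE^d$ satisfies
\[
    v_K(2\eps) ~\lesssim~ \frac{f_K(\eps)^{\gamma_{d,k}}}{\eps^{(d-1-k)/2}}\,\log^{2d}\frac1\eps ,
\]
and the same holds with $v_K$ and $f_K$ interchanged.
\item[$(ii)$] If $\kappa\ge\sqrt d$, then $\gamma_{d,k}$ cannot be replaced by a number smaller than $\lfloor (k+1)^2/4\rfloor/d$, whatever the power of the logarithm.
\end{enumerate}
\end{theorem}

The two exponents differ by a factor of at most $2d/(d-k)<4$. For nearest neighbor searching, the point is that $\gamma_{d,k}$ remains at most $1$ until $k$ reaches about $\sqrt{2d}$.

\begin{theorem}[Nearest neighbor searching] \label{thm:ann}
Let $k$ be the largest integer with $k(k+3) \le 2d+2$, so that $k>\sqrt{2d}-5/2$. For any $n$ points in $\RE^d$, there is a data structure that answers Euclidean $(1+\eps)$-approximate nearest neighbor queries in time $O(\log(n/\eps))$ and uses space
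\[
    O\!\left(\frac{n}{\eps^{(d-k)/2}}\,\log^{2d+3}\frac1\eps\right).
\]
\end{theorem}

Ignoring logarithms, the space drops from $n/\eps^2$ to $n/\eps$ in $\RE^4$, and from $n/\eps^4$ to $n/\eps^{5/2}$ in $\RE^8$. We use the real RAM with square root, floor, and logarithm, and we do not analyze preprocessing time.

One might hope to do much better by splitting the points into a few groups and searching each separately. Our last result rules this out in a model based on Erickson's polyhedral covers~\cite{Eri00}. A cover of cost $t$ is a stored family of polyhedra, each defined by at most $h$ inequalities, such that $t$ of them suffice to verify the answer to any query. (The definition is given in Section~\ref{s:lower}.)

\begin{theorem}[Lower bound for polyhedral covers] \label{thm:lower}
Fix $d \ge 16$ and $h \ge 1$. There is a constant $c=c(d,h)$ such that for all sufficiently small $\eps$ and all integers $t \ge 1$ and $n \ge t\,\eps^{-\sqrt d}$, there is a set of at most $n$ points in $\RE^d$ for which every polyhedral cover of cost $t$ has size at least
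\[
    \frac{n}{\eps^{d/2-2\sqrt d}}\cdot\frac{1}{\bigl(t\log(n/\eps)\bigr)^{c}} .
\]
\end{theorem}

The closest earlier results of which we are aware are the following. Arya, Arya, da Fonseca, and Mount~\cite{AAFM22} count the Macbeath regions of a given volume by comparing a body with its polar. Vernicos and Walsh~\cite{VeW21} relate Hilbert volume growth to the number of flags of approximating polytopes. In the plane, Berck, Bernig, and Vernicos~\cite{BBV10} bound this growth by the dimension of the set of extreme points. Erickson~\cite{Eri05} bounds the size of three-dimensional Delaunay triangulations in terms of the spread of the points.

\subsection{Overview of Techniques}

We pack $(1-\eps)K$ with Macbeath regions and sort them by the lengths $\ell_1 \ge \dots \ge \ell_d$ of all their axes. The last axis measures the distance to $\partial K$. Two estimates then pull in opposite directions.

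The first holds for every convex body. It shows that Dudley's bound can be attained only by regions whose first $d-1$ axes all have length about $\sqrt{\ell_d}$, and that each axis of a different length reduces the count. The proof uses the gradient of a barrier function to map the regions to disjoint subsets of a bounded set.

The second uses the vertices. A region lies within distance $O(\ell_j)$ of a flat through $j$ vertices, and these vertices, with crudely rounded weights, determine its position. So if there are many regions and few vertices, then the first several axes must be long. A weighted geometric mean of the two estimates eliminates the axis lengths and gives Theorem~\ref{thm:cover}.

The data structure follows the plan of~\cite{AFM17,AFM18}. The new ingredient is that the size of each local structure is at most linear in the number of points it involves, with a coefficient well below Dudley's bound.

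\subsection{Organization}

Section~\ref{s:prelim} fixes notation and recalls the facts we need about Macbeath regions. Section~\ref{s:class} proves the two estimates, and Section~\ref{s:cover} derives Theorems~\ref{thm:cover} and~\ref{thm:approx} from them. Section~\ref{s:ann} presents the data structure, and Section~\ref{s:lower} proves the lower bound.

\section{Preliminaries} \label{s:prelim}

Let $K$ be a $\kappa$-fat convex body with support function $h_K$ and polar $K^\circ$. Note that $\kappa K^\circ$ is also $\kappa$-fat. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_D$ for the gauge of a convex body $D$.

\subsection{Hilbert Geometry and Macbeath Regions}

For $x \in K$ and $u \in \RE^d$, define the \emph{slack} $s(x,u) := h_K(u)-\inner{x}{u} \ge 0$. The distance from $x$ to $\partial K$ is $\delta(x) := \min_{|u|=1} s(x,u)$. The \emph{Hilbert distance} between $x,y \in \interior(K)$ is
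\begin{equation} \label{eq:hilbert}
    \dist^H_K(x,y) ~=~ \frac12\log\sup_{u\ne0}\frac{s(x,u)}{s(y,u)} + \frac12\log\sup_{u\neq0}\frac{s(y,u)}{s(x,u)}.
\end{equation}
Both terms are nonnegative, and the distance is unchanged when one linear map is applied to $K$, $x$, and $y$. We use the following case of the duality theorem of Arya and Mount~\cite[Theorem~1(i)]{ArM26}.

\begin{lemma}[Covering duality] \label{lem:dual}
There is an absolute constant $c$ such that, for convex bodies $G \subset \interior(K)$ in $\RE^d$ with the origin in $\interior(G)$,
$\;c^{-d} N^H_{G^\circ}(K^\circ) \le N^H_K(G) \le c^{d} N^H_{G^\circ}(K^\circ)$.
\end{lemma}

For $x \in \interior(K)$, let
\[
    A(x) ~:=~ (K-x)\cap(x-K) ~=~ \{w : |\inner{w}{u}| \le s(x,u) \text{ for all } u\}.
\]
The \emph{Macbeath region} of scale $\lambda$ at $x$ is $M(x,\lambda) := x+\lambda A(x)$. Let $E(x)$ be the John ellipsoid of $A(x)$, so that $E(x) \subseteq A(x) \subseteq \sqrt d\,E(x)$, and let $\ell_1(x) \ge \dots \ge \ell_d(x)$ be its semi-axes. The set $A(x)$ contains $\delta(x)B$, and it lies in $\kappa B$ and in a slab of half-width $\delta(x)$. Hence $\ell_1(x) \le \kappa$ and $\ell_d(x) \asymp \delta(x)$.

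The next lemma collects standard properties.

\begin{lemma} \label{lem:mac}
Let $x,y \in \interior(K)$.
\begin{enumerate}
\item[$(i)$] If $y \in M(x,\lambda)$ and $\lambda<1$, then $|s(y,u)-s(x,u)| \le \lambda s(x,u)$ for all $u$. Consequently, $(1-\lambda)A(x) \subseteq A(y) \subseteq (1+\lambda)A(x)$ and $|\delta(y)-\delta(x)| \le \lambda\delta(x)$.
\item[$(ii)$] If $M(x,\lambda)$ meets $M(y,\lambda)$ and $\lambda \le 1/3$, then $y \in M(x,3\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~(i) follows from the second description of $A(x)$. For~(ii), applying~(i) at a common point gives $(1-\lambda)A(y) \subseteq (1+\lambda)A(x)$, so $A(y) \subseteq 2A(x)$. Thus $y-x \in \lambda A(x)+\lambda A(y) \subseteq 3\lambda A(x)$.
\end{proof}

\subsection{Nets and Shape Classes} \label{s:nets}

Set $G := (1-\eps)K$ and $\eta := 1/(12\sqrt d)$. Every $x \in G$ has $\delta(x) \ge \eps$. A \emph{net} is a maximal set $Z \subset G$ for which the regions $M(z,\eta)$, $z \in Z$, are pairwise disjoint. By Lemma~\ref{lem:mac}(ii),
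\begin{equation} \label{eq:netcover}
    G ~\subseteq~ \bigcup_{z\in Z}\bigl(z+\tfrac14E(z)\bigr) ~\subseteq~ \bigcup_{z\in Z} M\bigl(z,\tfrac14\bigr).
\end{equation}

\begin{lemma} \label{lem:net}
A Hilbert ball of radius $r=O(1)$ contains $O(1)$ points of $Z$, and $|Z| \asymp N^H_K(G)$.
\end{lemma}

\begin{proof}
If $\dist^H_K(x,z) \le r$, then $e^{-2r} \le s(z,u)/s(x,u) \le e^{2r}$ by Eq.~\eqref{eq:hilbert}. Hence $M(z,\eta)$ lies in $M(x,2e^{2r})$ and has volume at least $(\eta e^{-2r})^d\vol(A(x))$. Comparing volumes proves the first claim, and with it $|Z| \lesssim N^H_K(G)$. Conversely, by Lemma~\ref{lem:mac}(i), each $M(z,\frac14)$ lies in the unit Hilbert ball about $z$, so Eq.~\eqref{eq:netcover} gives $N^H_K(G) \le |Z|$.
\end{proof}

Given powers of two $\ell_1 \ge \dots \ge \ell_d$, the corresponding \emph{shape class} consists of all $z \in Z$ with $\ell_i \le \ell_i(z)<2\ell_i$ for every $i$. Since $\eps \lesssim \ell_i(z) \lesssim 1$, there are $O(\log^d(1/\eps))$ nonempty classes.

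\section{Two Bounds for a Shape Class} \label{s:class}

In this section, we fix a nonempty shape class with parameters $\ell_1,\dots,\ell_d$, and we let $\nu$ be its size. If $z$ is in the class, then $\delta(x) \asymp \ell_d$ for all $x \in M(z,\eta)$.

\subsection{A Bound from Curvature}

The following proof uses the universal barrier of Nesterov and Nemirovskii~\cite{NeN94}, together with Minty's parametrization of a monotone map~\cite{Min62}.

\begin{lemma} \label{lem:curv}
$\displaystyle \nu\prod_{i=1}^{d-1}\max\Bigl(\ell_i,\frac{\ell_d}{\ell_i}\Bigr) ~\lesssim~ 1$.
\end{lemma}

\begin{proof}
For $x \in \interior(K)$, let $F(x) := \log\int_{\RE^d} e^{-s(x,u)}\,du$. This function is smooth. Its gradient and Hessian are the mean and covariance of the random vector $U$ whose density is proportional to $e^{-s(x,\cdot)}$. The function $s(x,\cdot)$ is the gauge of $Q := (K-x)^\circ$, so the integral equals $d!\vol(Q)$ and $\mathbb{E}\,s(x,U)=d$. Since $s(x,u) \ge \delta(x)|u|$, we obtain
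\begin{equation} \label{eq:grad}
    |\nabla F(x)| ~\le~ d/\delta(x).
\end{equation}

Next, fix $w \in \RE^d$. The range of $\inner{w}{\cdot}$ on $Q$ has length
\[
    \omega ~:=~ \|w\|_{K-x}+\|{-w}\|_{K-x} ~\ge~ \|w\|_{A(x)}.
\]
Shrink $Q$ by the factor $1/3$ toward a maximizer of $\inner{w}{\cdot}$, and also toward a minimizer. This gives two subsets of $Q$ on which the values of $\inner{w}{\cdot}$ differ by at least $\omega/3$. The density of $U$ on $Q$ is at least $1/(e\,d!\vol(Q))$, so each subset has probability $\gtrsim 1$. Therefore,
\begin{equation} \label{eq:hess}
    \inner{\nabla^2F(x)\,w}{w} ~=~ \operatorname{Var}\inner{w}{U} ~\gtrsim~ \|w\|_{A(x)}^2 .
\end{equation}

Consider the map $\Phi(x) := x+\ell_d\nabla F(x)$. It is the gradient of a strictly convex function, and hence it is injective. Let $z$ be in the class and let $x \in M(z,\eta)$. Since $A(x) \subseteq 2\sqrt d\,E(z)$, Eq.~\eqref{eq:hess} shows that $\nabla^2F(x)$ dominates a constant multiple of a matrix with eigenvalues $\ell_i(z)^{-2}$. Thus $\det D\Phi(x) \gtrsim \prod_{i\le d}(1+\ell_d/\ell_i^2)$. As $\vol(M(z,\eta)) \asymp \prod_{i \le d}\ell_i$, we have
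\[
    \vol\bigl(\Phi(M(z,\eta))\bigr) ~\gtrsim~ \prod_{i=1}^{d}\Bigl(\ell_i+\frac{\ell_d}{\ell_i}\Bigr) ~\ge~ \prod_{i=1}^{d-1}\max\Bigl(\ell_i,\frac{\ell_d}{\ell_i}\Bigr).
\]
These $\nu$ images are pairwise disjoint, and by Eq.~\eqref{eq:grad} they all lie in a ball of radius $O(1)$. The lemma follows.
\end{proof}

\subsection{A Bound from the Vertices}

We now assume that $G \subseteq P \subseteq K$, where the polytope $P$ has at most $m$ vertices. Set $\widetilde m := m\log(1/\eps)$. We first show that every Macbeath region comes close to one of a short list of points.

\begin{lemma} \label{lem:anchor}
For each $1 \le j \le d-1$, there is a set $Y_j \subset \RE^d$ of $O(\widetilde m^{\,j})$ points with the following property. For every $z \in G$, there exist $y \in Y_j$ and $\tilde z \in M(z,\eta/2)$ such that $|\tilde z-y| \lesssim \ell_j(z)$.
\end{lemma}

\begin{proof}
Set $\tau := \eta/(4d(d+\kappa))$. Let $\mathcal T$ consist of $0$ and all the numbers $\pm\tau\eps(1+\tau)^r$, $r=0,1,\dots$, that lie in $[-d,d]$. Then $|\mathcal T| \lesssim \log(1/\eps)$, and each $t \in [-d,d]$ is within $\tau(|t|+\eps)$ of some element of $\mathcal T$. Let $Y_j$ be the set of all points
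\[
    v_0+\sum_{i=1}^{j-1}\tilde t_i\,(v_i-v_0),
\]
where $v_0,\dots,v_{j-1}$ are vertices of $P$ and $\tilde t_i \in \mathcal T$. It has the required size.

Given $z \in G$, use Carath\'eodory's theorem to write $z=\sum_{i=0}^d\lambda_iv_i$ as a convex combination of vertices of $P$, where $\lambda_0$ is the largest weight. Slack is affine in its first argument and nonnegative on $K$, so $\lambda_i s(v_i,u) \le s(z,u)$. Hence
\[
    |\inner{\lambda_i(v_i-z)}{u}| ~=~ |\lambda_is(z,u)-\lambda_is(v_i,u)| ~\le~ s(z,u),
\]
that is, $\lambda_i(v_i-z) \in A(z)$. Since $\lambda_i \le \lambda_0$, the vectors $b_i := \lambda_i(v_i-v_0)$ satisfy
\[
    b_i \in 2A(z) \qquad\text{and}\qquad b_1+\dots+b_d=z-v_0 .
\]

Let $\pi$ be the orthogonal projection onto the span of the $j-1$ longest axes of $E(z)$. Every $w \in A(z)$ satisfies $|w-\pi w| \le \sqrt d\,\ell_j(z)$. Among the vectors $\pi b_i$, choose a basis $(\pi b_i)_{i\in I}$ of their span whose parallelepiped has the largest volume. Then $|I| \le j-1$, and by Cramer's rule every $\pi b_r$ is a combination of this basis with coefficients in $[-1,1]$. Thus $\pi(z-v_0)=\sum_{i\in I}c_i\,\pi b_i$, where $|c_i| \le d$. Define
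\[
    z' ~:=~ v_0+\sum_{i\in I}c_ib_i .
\]
The vector $z-z'$ lies in $(2d+2d^2)A(z)$ and in the kernel of $\pi$. Therefore $|z-z'| \lesssim \ell_j(z)$.

Finally, round each $c_i\lambda_i$ to some $\tilde t_i \in \mathcal T$, with error at most $\tau(d\lambda_i+\eps)$, and let $y := v_0+\sum_{i\in I}\tilde t_i(v_i-v_0) \in Y_j$. We have $\lambda_i(v_i-v_0) \in 2A(z)$ and $\eps(v_i-v_0) \in 2\kappa\eps B \subseteq 2\kappa A(z)$. Summing over $I$ gives
\[
    y-z' ~\in~ 2\tau d(d+\kappa)A(z) ~=~ \tfrac{\eta}{2}A(z).
\]
So $\tilde z := z+(y-z')$ lies in $M(z,\eta/2)$, and $|\tilde z-y|=|z-z'| \lesssim \ell_j(z)$.
\end{proof}

Packing the regions around each point of $Y_j$ gives the second estimate.

\begin{lemma} \label{lem:vert}
For each $1 \le j \le d-1$, we have $\displaystyle \nu ~\lesssim~ \widetilde m^{\,j}\prod_{j<i<d}\frac{\ell_j}{\ell_i}$.
\end{lemma}

\begin{proof}
Assign each $z$ in the class to the point $y \in Y_j$ given by Lemma~\ref{lem:anchor}, and define
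\[
    D_z ~:=~ \tilde z+\tfrac\eta2\bigl(E(z)\cap\ell_jB\bigr) ~\subseteq~ M(z,\eta).
\]
These sets are pairwise disjoint. Since $E(z)\cap\ell_jB$ contains an ellipsoid with semi-axes $\min(\ell_i,\ell_j)$, we have $\vol(D_z) \gtrsim \ell_j^{\,j}\,\ell_{j+1}\cdots\ell_d$.

Fix $y$. The sets $D_z$ assigned to $y$ lie in the convex body $K' := K\cap(y+C\ell_jB)$, for a suitable constant $C$. They lie within distance $O(\ell_d)$ of $\partial K$, and hence of $\partial K'$. The points of a convex body within distance $t$ of its boundary have volume at most $t$ times its surface area, and the surface area of $K'$ is $O(\ell_j^{\,d-1})$. So these sets have total volume $O(\ell_d\,\ell_j^{\,d-1})$, and their number is $O\bigl(\prod_{j<i<d}\ell_j/\ell_i\bigr)$. Summing over $Y_j$ completes the proof.
\end{proof}

\section{Upper Bounds for Coverings and Approximations} \label{s:cover}

We now eliminate the axis lengths from Lemmas~\ref{lem:curv} and~\ref{lem:vert}.

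\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Write $\gamma := \gamma_{d,k}$, and suppose first that the approximating polytope $P$ has at most $m$ vertices. Fix a net and a nonempty shape class of size $\nu$. Define
\[
    \varphi := \nu\,\ell_1\cdots\ell_{d-1}
    \qquad\text{and}\qquad
    W_j := \ell_1\cdots\ell_{j-1}\,\ell_j^{\,d-j} \quad (1\le j\le d-1),
\]
and set $\ell_0 := W_0 := 1$. Lemma~\ref{lem:curv} implies that $\varphi \lesssim 1$, and Lemma~\ref{lem:vert} states that
\begin{equation} \label{eq:W}
    W_j ~\gtrsim~ \varphi\,\widetilde m^{-j}.
\end{equation}

For $1 \le j \le k+1$, let $c_j := (k+1-j)/(d-j)$. This sequence is decreasing and $c_{k+1}=0$. Also,
\[
    \sum_{j=1}^k(c_j-c_{j+1}) ~=~ \frac{k}{d-1} ~\le~ \frac12
    \qquad\text{and}\qquad
    \sum_{j=1}^kj\,(c_j-c_{j+1}) ~=~ \sum_{j=1}^kc_j ~=~ \gamma .
\]
Since $W_j/W_{j-1}=(\ell_j/\ell_{j-1})^{d-j}$, we have
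\[
    \ell_1\cdots\ell_k ~=~ \prod_{j=1}^k\Bigl(\frac{\ell_j}{\ell_{j-1}}\Bigr)^{k+1-j}
    ~=~ \prod_{j=1}^k\Bigl(\frac{W_j}{W_{j-1}}\Bigr)^{c_j}
    ~=~ \prod_{j=1}^kW_j^{\,c_j-c_{j+1}} .
\]
The last exponents are nonnegative, so Eq.~\eqref{eq:W} and $\varphi \lesssim 1$ yield
\begin{equation} \label{eq:long}
    \ell_1\cdots\ell_k ~\gtrsim~ \varphi^{k/(d-1)}\,\widetilde m^{-\gamma} ~\gtrsim~ \varphi^{1/2}\,\widetilde m^{-\gamma}.
\end{equation}

On the other hand, Lemma~\ref{lem:curv} gives $\nu\,\ell_1\cdots\ell_k\prod_{k<i<d}(\ell_d/\ell_i) \lesssim 1$. Multiplying both sides by $\varphi$, we obtain
\[
    \nu^2\,(\ell_1\cdots\ell_k)^2\,\ell_d^{\,d-1-k} ~\lesssim~ \varphi .
\]
After substituting Eq.~\eqref{eq:long}, the factor $\varphi$ cancels. As $\ell_d \gtrsim \eps$, we are left with
\[
    \nu ~\lesssim~ \widetilde m^{\,\gamma}\,\eps^{-(d-1-k)/2}.
\]
There are $O(\log^d(1/\eps))$ classes and $\gamma \le d$, so the desired bound follows from Lemma~\ref{lem:net}.

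Suppose instead that $P$ has at most $m$ facets. Then $(1-\eps)P^\circ$ has at most $m$ vertices, and it $\eps$-approximates $K^\circ$. By Lemma~\ref{lem:dual} and invariance under scaling,
\[
    N^H_K\bigl((1-\eps)K\bigr) ~\asymp~ N^H_{K^\circ/(1-\eps)}(K^\circ) ~=~ N^H_{K^\circ}\bigl((1-\eps)K^\circ\bigr).
\]
Applying the first case to $\kappa K^\circ$ completes the proof.
\end{proof}

Theorem~\ref{thm:cover} also constrains volume growth. The Hilbert ball of radius $R$ about the origin lies in $(1-e^{-2R})K$, and unit balls have Holmes--Thompson volume $O(1)$~\cite[Section~3]{ArM26}. Hence, if $v_K(\eps)$ or $f_K(\eps)$ is at most $\eps^{-a/2+o(1)}$, then the volume entropy of $K$ is at most $d-1-k+a\gamma_{d,k}$. The case $k=0$ is the bound $d-1$ of Tholozan~\cite{Tho17} and of Vernicos and Walsh~\cite{VeW21}.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
For~(i), let $Z$ be a net. Given $u \ne 0$, choose $x \in G$ with $s(x,u)=\eps h_K(u)$. By Eq.~\eqref{eq:netcover} and Lemma~\ref{lem:mac}(i), some $z \in Z$ has $s(z,u) \le \frac43\eps h_K(u)$. Therefore $(1-2\eps)K \subseteq \conv(Z) \subseteq K$, and $v_K(2\eps) \le |Z|$. Lemma~\ref{lem:net} and Theorem~\ref{thm:cover} give the stated inequality. Since $f_K=v_{K^\circ}$, the interchanged inequality follows by polarity.

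For~(ii), let $K$ be a product of $j$ Euclidean unit balls whose dimensions $d_i$ sum to $d$ and are at most $\lceil d/j\rceil$. This body is $\sqrt j$-fat. Approximating each factor by Dudley's theorem gives
\[
    f_K(\eps) ~\lesssim~ \sum_{i=1}^j\eps^{-(d_i-1)/2} ~\lesssim~ \eps^{-d/(2j)}.
\]
In each factor, choose $\gtrsim\eps^{-(d_i-1)/2}$ unit vectors at mutual distances greater than $4\sqrt{j\eps}$. For each tuple $u=(u_1,\dots,u_j)$ of these, a polytope that $2\eps$-approximates $K$ has a vertex $x=(x_1,\dots,x_j)$ with $\inner{x}{u} \ge j(1-2\eps)$. This forces $\inner{x_i}{u_i} \ge 1-2j\eps$, and so $|x_i-u_i| \le 2\sqrt{j\eps}$, for all $i$. Distinct tuples thus need distinct vertices, and $v_K(2\eps) \gtrsim \eps^{-(d-j)/2}$.

If~(i) holds with an exponent $\gamma$, then letting $\eps \to 0$ gives $d-j \le \gamma d/j+d-1-k$, that is, $\gamma \ge j(k+1-j)/d$. Now take $j=\lceil(k+1)/2\rceil$.
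\end{proof}

\section{Nearest Neighbor Searching} \label{s:ann}

\subsection{Ray Shooting}

We first turn a covering into a search structure. The method is that of~\cite{AFM17,AbM18}. We give the details because we need the space to be proportional to the covering number.

\begin{lemma} \label{lem:ray}
Let $K \subset \RE^d$ be a $\kappa$-fat polytope, and let $G=(1-\eps)K$. There is a data structure of size $O(N^H_K(G))$ with the following property. Given a ray that starts in $\frac12K$, it returns in $O(\log(1/\eps))$ time a point $y \in K\setminus G$ on the ray, together with a facet of $K$ whose hyperplane is within distance $3\kappa\eps$ of $y$.
\end{lemma}

\begin{proof}
Let $Z$ be a net. For $z \in Z$, call $z+\frac14E(z)$ its \emph{inner} ellipsoid and $z+\frac12E(z)$ its \emph{outer} ellipsoid. Call $z'$ a \emph{neighbor} of $z$ if the inner ellipsoid of $z'$ meets the outer ellipsoid of $z$. Neighbors are at Hilbert distance $O(1)$, so by Lemma~\ref{lem:net} each $z$ has $O(1)$ of them. With each $z$, we store $E(z)$, its neighbors, and the facet whose hyperplane is nearest to $z$. We also store a list of the points $z$ whose inner ellipsoids meet $\frac12K$. These have $\delta(z) \ge 2/5$, so there are $O(1)$ of them. The total size is $O(|Z|)=O(N^H_K(G))$.

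To answer a query, use the list to find an inner ellipsoid containing the start of the ray. In general, suppose that the current point lies in the inner ellipsoid of $z$. Advance to the point $y$ at which the ray leaves the outer ellipsoid of $z$. If $y$ lies in the inner ellipsoid of a neighbor, then continue from that neighbor. Otherwise, return $y$ and the facet stored with $z$.

On termination, $y \in M(z,\frac12) \subseteq K$, and $y \notin G$ by Eq.~\eqref{eq:netcover}. Hence $\delta(y) \le \kappa\eps$. By Lemma~\ref{lem:mac}(i), $\delta(z) \le 2\kappa\eps$, and the stored hyperplane is within $\frac32\delta(z) \le 3\kappa\eps$ of $y$.

To bound the time, let $x$ be the current point, and let $r \le 2\kappa$ be the distance from $x$ to $\partial K$ along the ray. The distance in the opposite direction is at least $1/2$, so $A(x)$ has radius at least $r/(4\kappa)$ in the direction of the ray. The outer ellipsoid of $z$ contains $x+\frac14E(z)$, and $A(x) \subseteq \frac54\sqrt d\,E(z)$. Thus the step has length at least $r/(20\kappa\sqrt d)$, and $r$ shrinks by a constant factor. Since $r \ge \eps/2$ throughout, there are $O(\log(1/\eps))$ steps, each taking constant time.
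\end{proof}

Shooting from the origin toward a query point decides approximate membership. So, for polytopes with $m$ facets, approximate membership queries take logarithmic time with the space bound of Theorem~\ref{thm:cover}.

\subsection{Reduction to Ray Shooting}

The reduction is a variant of those in~\cite{AMM09,AFM18}. What matters is that the local problems together involve only $O(n\log(1/\eps))$ points.

\begin{proof}[Proof of Theorem~\ref{thm:ann}]
Let $X$ be the given set of points, which we call \emph{sites}. It suffices to achieve the factor $1+O(\eps)$ for small $\eps$. The choice of $k$ ensures that $k \le d/2$ and
\begin{equation} \label{eq:gamma1}
    \gamma_{d+1,k} ~\le~ \frac{k(k+1)}{2(d+1-k)} ~\le~ 1 .
\end{equation}

\emph{Local problems.} Order the sites farthest-first~\cite{Gon85}. Let $r(p)$ be the distance from $p$ to its predecessors, with $r(p)=\infty$ for the first site. Then $|p-p'| \ge \min(r(p),r(p'))$ for distinct sites, and every site is within distance $\sigma$ of $X_\sigma := \{p : r(p)>\sigma\}$.

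For each power of two $\rho$, partition $\RE^d$ into a grid of cubes of diameter $\rho$. For such a cube $Q$, let $R(Q)$ be the set of sites of $X_{\eps\rho}$ within distance $4\rho$ of its center. Call $Q$ \emph{active} if $|R(Q)| \ge 2$. At most one site of $R(Q)$ has $r(p)>8\rho$, so in an active cube at least half of them satisfy $\eps\rho<r(p) \le 8\rho$. A given site satisfies this for $O(\log(1/\eps))$ values of $\rho$, and for each value it belongs to $O(1)$ of the sets $R(Q)$. Therefore,
\begin{equation} \label{eq:total}
    \sum_{Q\text{ active}}|R(Q)| ~\lesssim~ n\log(1/\eps).
\end{equation}

\emph{The structure for an active cube.} Translate and scale so that $Q$ is centered at the origin and $\rho=1$. Let $\psi(x) := \max_{p\in R(Q)}\bigl(2\inner{p}{x}-|p|^2\bigr)$ and $b := 17+8\sqrt d$, and define
\[
    K_Q ~:=~ \bigl\{(x,t) \in [-1,1]^d\times\RE : \psi(x)-b \le t \le 1\bigr\} ~\subset~ \RE^{d+1}.
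\]
Since $|\psi| \le b-1$ on $[-1,1]^d$, this polytope contains $[-1,1]^{d+1}$ and is $O(1)$-fat. It has at most $|R(Q)|+2d+1$ facets. We build the structure of Lemma~\ref{lem:ray} for $K_Q$. By Theorem~\ref{thm:cover} in dimension $d+1$ and Eq.~\eqref{eq:gamma1}, its size is
\[
    O\bigl(|R(Q)|\;\eps^{-(d-k)/2}\log^{2d+2}(1/\eps)\bigr).
\]
Summing with Eq.~\eqref{eq:total} gives the claimed space bound.

Given $q \in Q$, shoot the vertical ray downward from $(q,0) \in \frac12K_Q$. The returned point $(q,t)$ is at distance at least $1/2$ from the top and side facets. So, for small $\eps$, the returned facet belongs to some $p \in R(Q)$, and
\[
    2\inner{p}{q}-|p|^2 ~\ge~ t+b-O(\eps) ~\ge~ \psi(q)-O(\eps).
\]
In the original scale, this says that
\begin{equation} \label{eq:local}
    |q-p|^2 ~\le~ \dist(q,R(Q))^2+O(\eps\rho^2).
\end{equation}

\emph{Answering a query.} In addition, we store the active cubes in a balanced search tree, and we store the structure of Arya \emph{et al.}~\cite{AMN98}, which uses $O(n)$ space and finds a $2$-approximate nearest neighbor in $O(\log n)$ time.

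Given $q$, find such a neighbor $\tilde p$, and return it if $\tilde p=q$. Otherwise, let $\rho$ be the power of two with $\rho \le |q-\tilde p|<2\rho$, and look up the cube $Q$ of diameter $\rho$ that contains $q$. Let $p^*$ be a nearest site and let $r^* := |q-p^*|$, so that $\rho/2 \le r^*<2\rho$. Each of $p^*$ and $\tilde p$ is within $\eps\rho$ of a site of $X_{\eps\rho}$, and these sites belong to $R(Q)$.

If $Q$ is not active, then the two sites coincide. Hence $|q-\tilde p| \le r^*+2\eps\rho \le (1+4\eps)r^*$, and we return $\tilde p$. If $Q$ is active, then $\dist(q,R(Q)) \le r^*+\eps\rho$, and by Eq.~\eqref{eq:local} ray shooting returns a site at distance $(1+O(\eps))r^*$. The total time is $O(\log(n/\eps))$.
\end{proof}

\section{A Lower Bound for Polyhedral Covers} \label{s:lower}

Lift each $x \in \RE^d$ to $\hat x := (x,|x|^2)$. For a set of sites $X$ and a query $q$, let $f_q$ be the affine function on $\RE^{d+1}$ with
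\[
    f_q(\hat x) ~=~ |x-q|^2-\frac{\dist(q,X)^2}{(1+\eps)^2}.
\]
A correct answer to $q$ is certified only if one shows that $f_q \ge 0$ at every lifted site. A \emph{polyhedral cover of cost $t$} is a family of polyhedra in $\RE^{d+1}$, each an intersection of at most $h$ halfspaces, such that for every $q$ the lifted sites are covered by at most $t$ members on which $f_q \ge 0$. This adapts Erickson's model for halfspace emptiness~\cite{Eri00}. Nothing is charged for finding the $t$ members, and they may split the sites differently for different queries.

The ray-shooting step above rests on certificates of this kind. Each outer ellipsoid can be covered by $O(1)$ simplices inside $K_Q$, and each such simplex is dual to a polyhedron with $d+2$ defining halfspaces that contains the lift of $R(Q)$.

As in~\cite{Eri00}, we turn incidences into tangencies by squaring. We use incidences with polynomial curves, which keeps the number of extra coordinates small.

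\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In this proof, constants may depend on $d$ and $h$. Let $j := \lfloor\sqrt d\rfloor$ and $\alpha := \lfloor d/j\rfloor-2$. Since $j \le d/j \le j+2$, we have $2 \le \alpha \le j$. Moreover,
\begin{equation} \label{eq:exponent}
    j\alpha+2j \le d \qquad\text{and}\qquad (j-1)\alpha ~\ge~ (j-1)(d/j-3) ~\ge~ d-4\sqrt d .
\end{equation}

\emph{One block of sites.} Let $T := jt$, let $L$ be a positive integer to be chosen, and let $U := \lfloor L/(jT^j)\rfloor$. A block has one site for each pair $(\theta,u) \in \{1,\dots,T\}\times\{0,\dots,L\}^\alpha$. It has one query for each curve
\[
    Y(\theta)=\sum_{i=0}^{j-1}Y_i\,\theta^i, \qquad Y_i \in \{0,\dots,U\}^\alpha .
\]
We say that $(\theta,u)$ \emph{lies on} $Y$ if $u=Y(\theta)$. Exactly $T$ sites lie on each curve, and any $j$ of them determine it.

Let $D_Y(\theta,u) := |u-Y(\theta)|^2/L^2$. This is $0$ for sites on $Y$ and at least $1/L^2$ for the others. Set $\vartheta := \theta/T$ and $w := u/L$. Expanding the square shows that $D_Y=\inner{a}{\xi}+a_0$, where
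\[
    \xi ~:=~ \bigl(|w|^2,\; w,\,\vartheta w,\dots,\vartheta^{j-1}w,\; \vartheta,\dots,\vartheta^{2j-2}\bigr),
\]
and $a$ and $a_0 \ge 0$ depend only on $Y$. The vector $\xi$ has $j\alpha+2j-1$ coordinates, and we pad it with zeros so that $\xi \in \RE^{d-1}$. The entries of $Y_iT^i/L$ lie in $[0,1]$, so there is a constant $C \ge 1$ that exceeds $|\xi|$, $|a|$, and $\sqrt{2a_0}$ for all sites and curves.

Place the site at $x := \bigl(\xi,\sqrt{C^2-|\xi|^2}\bigr)$ and the query at $q := (-a/2,0)$. Then
\[
    |x-q|^2 ~=~ r^2+D_Y(\theta,u), \qquad\text{where } r^2 := C^2+\tfrac14|a|^2-a_0 \in \bigl[\tfrac12C^2,\,2C^2\bigr].
\]
The nearest distance is $r$, and $D_Y \le f_q \le D_Y+\beta$ at the lifted sites, where $\beta := 4C^2\eps$. Choose $L := \lfloor1/(2\sqrt\beta)\rfloor$. Then
\begin{equation} \label{eq:gap}
    f_q \le \beta \text{ at the sites on } Y, \qquad\text{and}\qquad f_q \ge 4\beta \text{ at all other sites.}
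\end{equation}

\emph{Many blocks.} A block has $m := T(L+1)^\alpha$ sites, and $m \le n$ for small $\eps$. Take $\lfloor n/m\rfloor$ copies of the sites and queries, translated along a line with spacing $10C$. Eq.~\eqref{eq:gap} continues to hold, with the sites of other blocks counted among the other sites. Also, $f_q \lesssim n^2$ at all sites. Since $L \asymp \eps^{-1/2}$, Eq.~\eqref{eq:exponent} shows that the number of queries is
\begin{equation} \label{eq:queries}
    \Bigl\lfloor\frac nm\Bigr\rfloor(U+1)^{j\alpha} ~\ge~ \frac{n}{2m}\Bigl(\frac{L}{jT^j}\Bigr)^{j\alpha} ~\gtrsim~ \frac{n\,\eps^{-(d/2-2\sqrt d)}}{t^{O(1)}} .
\end{equation}

\emph{Each polyhedron serves few queries.} Consider a cover of cost $t$. For each query $q$, one of its $t$ polyhedra contains the lifts of at least $T/t=j$ sites on its curve. Assign $q$ to that polyhedron.

Fix a polyhedron $\Pi=\{g_1 \ge 0,\dots,g_h \ge 0\}$ to which some query is assigned. Let $W$ be the set of lifted sites in $\Pi$, and let $g_0 := 1$. If $q$ is assigned to $\Pi$, then by Farkas' lemma $f_q=\sum_{i=0}^h\mu_ig_i$ with $\mu_i \ge 0$. Restrict this identity to $W$, discard the $g_i$ that vanish on $W$, and scale the rest to have maximum $1$ on $W$. Then $\mu_i \lesssim n^2$. The \emph{pattern} of $q$ records, for each $i$, either that $\mu_i \le \beta/(h+1)$ or else the value of $\lfloor\log_2\mu_i\rfloor$. There are $O(\log^{h+1}(n/\eps))$ patterns.

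If $q$ and $q'$ are assigned to $\Pi$ and have the same pattern, then $f_{q'} \le 2f_q+\beta$ on $W$. Hence $f_{q'} \le 3\beta$ at $j$ sites on the curve of $q$. By Eq.~\eqref{eq:gap}, these sites also lie on the curve of $q'$, in the same block, and so $q=q'$. Thus $O(\log^{h+1}(n/\eps))$ queries are assigned to $\Pi$. Comparing this with Eq.~\eqref{eq:queries} proves the theorem.
\end{proof}

\section{Concluding Remarks}

We have shown that a convex body with few vertices, or with few facets, has a Hilbert covering number far below Dudley's bound. This lowers the exponent in the space needed for logarithmic-time nearest neighbor searching by $\Omega(\sqrt d)$. For polyhedral covers, a saving of larger order is impossible.

Three gaps remain. First, the exponent $\gamma_{d,k}$ is determined only to within a factor of about $2$ when $k=o(d)$. Products of balls suggest that when $m=\eps^{-a/2}$ and $a\ge1$, the covering number is at most $\eps^{-\frac d2\cdot\frac a{a+1}-o(1)}$. This would agree with McMullen's exponent at $a=1$ (for even $d$) and with Dudley's at $a=d-1$. We have not been able to prove it.

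Second, the coefficients of $\sqrt d$ in Theorems~\ref{thm:ann} and~\ref{thm:lower} do not match, and the lower bound says nothing about data structures outside its model. Finally, it would be useful to construct the nets in time close to their size.

\end{document}
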